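# Strong unique continuation fails under non-negative Ricci curvature in dimension 3

Claude

*Autonomous unpublished manuscript*

ABSTRACT: For each n ≥ 3, this paper constructs an n-dimensional, non-collapsed limit of manifolds with non-negative Ricci curvature on which a non-zero harmonic function vanishes to infinite order at a point. The limit is ℝⁿ with a continuous, almost Euclidean metric, so all of its points are regular. The same method disproves the frequency conjecture of Colding and Minicozzi in every dimension n ≥ 3. Both constructions use the fact that the eigenspaces near a conical double eigenvalue form a non-trivial real line bundle.

## 1. Introduction

Let X be a pointed Gromov–Hausdorff limit of smooth, complete, n-dimensional Riemannian manifolds that obey the following conditions:

- *The Ricci curvatures are non-negative.*
- *The volumes of the unit balls about the base points have a positive lower bound.*

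(1.1)

Such a space is a *non-collapsed Ricci limit space*. With its Hausdorff measure, it is a non-collapsed RCD(0,n) space [DG]. A point of X is *regular* if every tangent cone there is ℝⁿ. A function u *vanishes to infinite order* at p if the supremum of |u| on the radius r ball about p is O(r^N) for every N as r → 0.

On a smooth manifold, a harmonic function that vanishes to infinite order at a point is zero near that point [Ar]. This is the strong unique continuation property. The question here is whether it survives the limit:

*If a harmonic function on a ball in X vanishes to infinite order at the center, must it be zero?*

(1.2)

The first theorem answers no, even when n = 3 and the center is regular. It uses g_E to denote the Euclidean metric.

**Theorem 1.1**: *Fix n ≥ 3 and δ ∈ (0,1). There are a continuous Riemannian metric g on ℝⁿ and a function u on the unit ball about the origin with these properties:*

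- *The metric g is smooth with non-negative Ricci curvature on ℝⁿ−0, and (1−δ)g_E ≤ g ≤ (1+δ)g_E.*
- *The space (ℝⁿ, g) is a pointed Gromov–Hausdorff limit of smooth, complete metrics on ℝⁿ that have non-negative Ricci curvature and obey the same two bounds.*
- *The function u is harmonic on the whole ball, is not identically zero, and vanishes to infinite order at the origin.*

The proof is in Section 6. Every point of this space is regular because g is continuous.

The closest earlier work is that of Deng and Zhao [DZ]. They used a weighted metric horn to show that strong unique continuation can fail on RCD(K,N) spaces with N ≥ 4. That example is collapsed, and its function vanishes to infinite order at the singular tip. It says nothing about N = 3, nor about regular points of non-collapsed spaces. Deng and Zhao also proved that strong unique continuation holds at regular points of non-collapsed limits with *two-sided* Ricci bounds. Theorem 1.1 shows that the upper bound cannot be dropped. Its dimension is the lowest possible, since planar divergence form equations with bounded, uniformly elliptic coefficients have the strong unique continuation property [Ale].

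The second theorem is about smooth manifolds. Let M be complete, with non-negative Ricci curvature and Euclidean volume growth. Write its Green's function with pole at p as a constant multiple of b^{2−n}. The version in [CM1] of Almgren's frequency function [Alm] for a harmonic function u is

$$N_u(r)=\frac{r\int_{b\le r}|\nabla u|^2}{\int_{b=r}u^2|\nabla b|}. \tag{1.3}$$

Colding and Minicozzi conjectured that N_u is bounded when u has polynomial growth; see [CM2] and Section 1 of [X]. Xu [X] proved this when the tangent cone at infinity is unique. A counterexample on the five-dimensional manifold ℝ³ × S² has recently been given in [PG]. The next theorem disproves the conjecture in all dimensions n ≥ 3, and does so with almost Euclidean metrics.

**Theorem 1.2**: *Fix n ≥ 3 and δ ∈ (0,1). There is a smooth, complete metric g on ℝⁿ with non-negative Ricci curvature and with (1−δ)g_E ≤ g ≤ (1+δ)g_E that has a harmonic function of polynomial growth whose frequency about the origin is unbounded.*

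The proof is in Section 7.

### a) Remarks about the proofs

The metrics are cones whose cross-section changes very slowly with the scale. This way of obtaining non-negative Ricci curvature is due to Perelman [Pe] and to Colding and Naber [CN]. The preprints [O] use moving cross-sections to exchange the growth rates of harmonic functions. Moving a solution through ever higher modes is also the idea behind the examples of Pliś [Pl] and Miller [Mi], which involve no curvature condition.

A solution that follows one eigenfunction of the cross-section must be carried past another where their eigenvalues cross. This has to be done exactly, because any remnant of the wrong mode eventually dominates. The exact passage is obtained here from topology. A loop of cross-sections around a double eigenvalue reverses the sign of an eigenfunction, and therefore that of a harmonic function. As the loop is contracted, this harmonic function must turn through every direction in a certain two-dimensional space. The intermediate value theorem then selects a loop that gives the desired direction.

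The sign reversal goes back to Herzberg and Longuet-Higgins [HL]. For the transversality of multiple eigenvalues, see Arnold [Arn], Colin de Verdière [CdV] and Teytel [Te]. Lemma 4.2 is a three circles lemma of the kind used in [S], [D] and [X]. The versions needed here are proved below.

The method gives no explicit rate of vanishing. It does not address weak unique continuation or lower bounds on sectional curvature.

### b) Examples

Two elementary examples illustrate these remarks. On an exact cone, take a harmonic function c r^α φ + r^{α′} φ′ with α < α′, where φ and φ′ are eigenfunctions on the cross-section. Its vanishing order is α′ if c = 0, and it is α if c ≠ 0, however small c is. This is why exactness is needed.

For the sign reversal, consider the matrices

$$\begin{pmatrix} y_1 & y_2\\ y_2 & -y_1\end{pmatrix}. \tag{1.4}$$

At (y₁, y₂) = (cos θ, sin θ), the vector (cos ½θ, sin ½θ) is an eigenvector. It changes sign as θ goes from 0 to 2π. Each of the two eigenspaces thus forms a Möbius bundle over the circle.

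### c) Table of contents

1. Introduction
2. Metrics on a cylinder
3. Eigenvalue crossings
4. Harmonic functions on the cylinder
5. Changing the order of growth
6. Proof of Theorem 1.1
7. Proof of Theorem 1.2

### d) Notation

The sphere S^{n−1} is denoted by S, its round metric by h₀, and its round measure by μ. The space of metrics on S has the C^∞ topology. The subspace of L²(S, μ) with mean zero is denoted by 𝕃, with inner product ⟨ , ⟩ and norm ‖·‖. If u is a function on ℝ × S, then u(t) is its restriction to {t} × S. Laplacians are non-positive operators. The letters c and C denote positive constants whose values can change between appearances.

## 2. Metrics on a cylinder

This section describes the metrics used in both theorems.

### a) Normalized cross-sections

Let h be a metric on S. Multiply it by a constant so that its measure, ϱμ, has the same total mass as μ. Solve Δ_{h₀}f = 1 − ϱ, and pull the metric back by the time 1 flow of the s-dependent vector field (1 + s(ϱ−1))⁻¹∇f. This is Moser's construction [Mo]. The result, denoted by ĥ, has measure μ. The map h → ĥ is continuous, takes smooth families to smooth families, and fixes h₀.

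Let λ₁(h) ≤ λ₂(h) ≤ ⋯ be the eigenvalues of −Δ_ĥ on 𝕃. Say that h has a *gap at j* if λ_j < λ_{j+1}. Say that h is *J-simple* if it has a gap at every j ≤ J.

### b) Profiles and legs

A *profile* P is a smooth map t → (a(t), h(t)) on ℝ, with a(t) ∈ [−1,1] and h(t) a metric on S. It is required to be constant on (−∞, 0] and on [t_P, ∞) for some t_P ≥ 0. Its value on the second interval is its *final value*. A profile defines a metric on ℝ × S:

$$g_P=\rho^2\,(dt^2+\hat h(t)),\qquad \rho(t)=\exp\int_0^t a. \tag{2.1}$$

Write H = ĥ(t) and use primes for t-derivatives. The trace of H′ is zero because the measure of H does not depend on t. The Gauss–Codazzi equations and the formula for a conformal change give

$$\begin{aligned}
\mathrm{Ric}(\partial_t,\partial_t)&=-(n-1)a'-\tfrac14|H'|_H^2,\\
\mathrm{Ric}(\partial_t,\cdot)|_{TS}&=\tfrac12\,\mathrm{div}_H H',\\
\mathrm{Ric}|_{TS}&=\mathrm{Ric}(H)-\big(a'+(n-2)a^2\big)H-\tfrac12H''+\tfrac12H'H^{-1}H'-\tfrac{n-2}{2}aH'.
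\end{aligned} \tag{2.2}$$

Call P *non-negative* if g_P has non-negative Ricci curvature.

An *allowed region* is a product I × 𝒪 of an open interval I ⊂ (−1,1) and a convex, open neighborhood 𝒪 of h₀ such that

$$\tfrac12h_0\le\hat h\le 2h_0\quad\text{and}\quad \mathrm{Ric}(\hat h)>(n-2)a^2\hat h\qquad\text{for all }(a,h)\in I\times\mathcal O. \tag{2.3}$$

The first condition implies that ½λ_j(h₀) ≤ λ_j(h) ≤ 2λ_j(h₀).

Fix a smooth function χ that is 0 on (−∞, 0], is 1 on [1, ∞), and has χ′ > 0 on (0,1). A *leg* is a smooth map from ℝ to an allowed region of the form

$$\gamma(s)=\big(a_*-\eta\chi(s),\,h(s)\big), \tag{2.4}$$

with η > 0 and with h(s) constant for s ≤ ¼ and for s ≥ ¾. A *family of legs* γ_σ depends smoothly on σ ∈ [0,1] and has initial and final values that do not depend on σ. A single leg is viewed as a constant family.

Suppose that the legs start at the final value of P. Given ε > 0 and T ≥ t_P, let P[σ, ε, T] be the profile that equals P for t ≤ T and equals γ_σ(ε(t−T)) for t ≥ T. It is said to be obtained by *appending* the leg.

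**Lemma 2.1**: *If P is non-negative and ε is sufficiently small, then P[σ, ε, T] is non-negative for all σ and all T ≥ t_P.*

***Proof of Lemma 2.1***: Let s = ε(t−T). Where s ∉ [¼, ¾] and t ≥ T, one has H′ = 0 and a′ ≤ 0, so the claim follows from (2.2) and (2.3). Where s ∈ [¼, ¾], the first line of (2.2) is at least cε − Cε², the second has norm at most Cε, and the third is at least (c − Cε)H. Such a quadratic form is positive definite when ε is small. ∎

## 3. Eigenvalue crossings

In this section, 𝒪 is a convex, open neighborhood of h₀. The first proposition says that crossings can be avoided. The second says that they can be encircled one at a time.

**Proposition 3.1**: *For each J, the J-simple metrics are dense in 𝒪. Any two of them are joined by a smooth path of J-simple metrics in 𝒪.*

**Proposition 3.2**: *There is an integer k(𝒪) ≥ 2 such that, whenever k(𝒪) ≤ k < J, there is a smooth map from a closed disk D to 𝒪 with these properties:*

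- *Every metric on D has a gap at each j ≤ J with j ≠ k.*
- *Every metric on ∂D also has a gap at k.*
- *The λ_k eigenspaces form the Möbius bundle over ∂D.*

These are proved in Sections 3b and 3d. Replacing h by ĥ affects neither multiplicities nor the isomorphism types of bundles of eigenspaces. The proofs therefore use the Laplacian of h itself.

### a) First order perturbations

Let E be the eigenspace of −Δ_h for an eigenvalue λ > 0. Consider a smooth, finite dimensional family of metrics through h. By standard perturbation theory [K], the eigenvalues near λ are those of a smoothly varying symmetric operator M on E. A smoothly varying isometry takes the eigenvectors of M to the eigenfunctions. The derivative of M at h in the direction of a symmetric tensor ξ is the form

$$q_\xi(\varphi,\psi)=-\int_S\langle\xi,\mathcal T(\varphi,\psi)\rangle_h\,d\mathrm{vol}_h,\qquad \mathcal T(\varphi,\psi)=d\varphi\odot d\psi-\tfrac12\big(\langle d\varphi,d\psi\rangle_h-\lambda\varphi\psi\big)h. \tag{3.1}$$

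Here ⊙ is the symmetric product, normalized so that dφ ⊙ dφ = dφ ⊗ dφ.

**Lemma 3.3**: *The forms q_ξ have these two properties:*

- *For each x ∈ S, the form φ(x)ψ(x) on E equals some q_ξ.*
- *Every symmetric form on a two-dimensional subspace of E is the restriction of some q_ξ.*

***Proof of Lemma 3.3***: Take ξ = fh and integrate by parts to obtain

$$q_{fh}(\varphi,\psi)=-\int_S\big(\lambda f-\tfrac{n-3}{4}\Delta_hf\big)\varphi\psi\,d\mathrm{vol}_h .$$

The operator acting on f is invertible. So the q_ξ include all forms ∫Fφψ with F smooth. They make up a finite dimensional vector space, which is closed. This gives the first bullet.

If the second bullet failed for the span of independent functions φ and ψ, then some non-zero quadratic form on ℝ² would vanish at (φ(x), ψ(x)) for all x. Its zero set lies in the union of two lines. A non-trivial combination of φ and ψ would then vanish on an open set, contrary to [Ar]. ∎

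### b) Proof of Proposition 3.1

Let h_s, s ∈ [0,1], be a segment in 𝒪. Consider the triples (s, φ, ψ) in which φ and ψ are orthonormal eigenfunctions of h_s for a common eigenvalue λ_j with j ≤ J. These triples form a compact set. By Lemma 3.3, there is therefore a finite dimensional space Ξ of symmetric tensors such that

$$\xi\mapsto\big(q_\xi(\varphi,\varphi)-q_\xi(\psi,\psi),\ q_\xi(\varphi,\psi)\big) \tag{3.2}$$

maps Ξ onto ℝ² for every triple. By compactness again, this remains true for the metrics h_s + ξ with ξ in a small ball B ⊂ Ξ about 0.

Fix j ≤ J and d ≥ 2. Consider the set of (s, ξ) where λ_j = ⋯ = λ_{j+d−1} is an eigenvalue of multiplicity exactly d. Locally, this is the set where M is a multiple of the identity. The surjectivity of (3.2) puts it locally in a submanifold of codimension 2. Its projection to B thus has measure zero.

It follows that the whole segment h_s + ξ is J-simple for almost every ξ ∈ B. This proves density. If the ends of the original segment are J-simple, take ξ small and join them to the ends of the new one by short segments. These are J-simple because J-simplicity is an open condition. A reparametrization makes the path smooth. ∎

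### c) The existence of crossings

**Lemma 3.4**: *If k is sufficiently large, then some metric in 𝒪 has λ_k = λ_{k+1}.*

***Proof of Lemma 3.4***: Let K generate the circle action that rotates the first two coordinates of ℝⁿ. Its round norm on S is at most 1. Define invariant metrics by h_s⁻¹ = h₀⁻¹ + sK ⊗ K, and fix τ > 0 so that h_s ∈ 𝒪 for s ∈ [0, τ]. The measure of h_s is (1 + s|K|²)^{−1/2}μ.

Suppose that all of these metrics have a gap at k. Let E_s be the span of the constants and the first k eigenfunctions. Then E₀ consists of the polynomials of degree at most ℓ for some ℓ, and ℓ is large when k is. The spaces E_s vary continuously, so they are isomorphic representations of the circle. This has two consequences.

First, E_τ ⊗ ℂ contains a non-zero f with Kf = iℓf. This function obeys

$$|df|^2_{h_\tau}\ge(1+\tau)|Kf|^2=(1+\tau)\ell^2|f|^2 .$$

Thus λ_k ≥ (1+τ)ℓ² for h_τ.

Second, the invariant part of E_τ has the same dimension as that of E₀. Because n ≥ 3, there is an invariant spherical harmonic of degree ℓ+1. Some non-zero invariant polynomial of degree at most ℓ+1 is therefore h_τ-orthogonal to the invariant part of E_τ, and hence to all of E_τ. Its Rayleigh quotient gives λ_{k+1} ≤ (1+τ)^{1/2}(ℓ+1)(ℓ+n−1) for h_τ.

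These two bounds are incompatible when ℓ is large. ∎

Take k(𝒪) ≥ 2 so that the lemma holds for all k ≥ k(𝒪).

### d) Proof of Proposition 3.2

The proof has four steps.

*Step 1*: This step makes the multiplicity exactly two. Let h be given by Lemma 3.4 and let E be the eigenspace of λ = λ_k. Suppose that E has dimension d and that exactly i of the eigenvalues with index less than k equal λ.

Choose d−2 points whose evaluation maps are linearly independent on E. By Lemma 3.3, a sum of their squares with suitable signs is a form q_{ξ₀} with i negative eigenvalues, d−i−2 positive eigenvalues, and a two-dimensional kernel. Choose ξ₁ and ξ₂ so that y₁q_{ξ₁} + y₂q_{ξ₂} restricts to this kernel as (1.4).

For the metrics h + s(ξ₀ + y₁ξ₁ + y₂ξ₂), the operator s⁻¹(M − λ) extends smoothly to s = 0, where it equals q_{ξ₀} + y₁q_{ξ₁} + y₂q_{ξ₂}. Near (s, y) = 0, its two eigenvalues closest to zero are those of a smooth, symmetric 2 × 2 matrix. The traceless part of this matrix vanishes at (s, y) = 0 and has invertible y-derivative there. By the implicit function theorem, it vanishes along a curve y = y(s). For small s > 0, this gives a metric in 𝒪 for which λ_k = λ_{k+1} has multiplicity exactly two.

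*Step 2*: Let h be any metric for which λ = λ_k = λ_{k+1} has multiplicity exactly two, and let E be the eigenspace. Let E′ be a two-dimensional space of eigenfunctions for a different eigenvalue λ′. This step proves:

*There is a tensor ξ for which q_ξ is a multiple of the inner product on E but not on E′.*

(3.3)

Choose orthonormal bases (φ, ψ) and (φ′, ψ′), and set Φ = φ + iψ and Φ′ = φ′ + iψ′. Extend q_ξ and 𝒯 complex bilinearly. The traceless parts of q_ξ on E and E′ are then encoded by the complex numbers q_ξ(Φ, Φ) and q_ξ(Φ′, Φ′). By Lemma 3.3, each takes all values as ξ varies.

Suppose that (3.3) is false. Then there is an invertible, real linear map L of ℂ with q_ξ(Φ′, Φ′) = L q_ξ(Φ, Φ) for all ξ. Hence 𝒯(Φ′, Φ′) = L𝒯(Φ, Φ) at every point. This implies that

$$\lambda'\,\Phi'^2=\lambda\,L(\Phi^2). \tag{3.4}$$

When n = 3, (3.4) follows by taking the trace. When n ≥ 4, apply a real linear functional on ℂ to the tensor identity. A traceless form in two variables factors, so the result reads 𝒯(φ₁, φ₂) = 𝒯(φ₃, φ₄) with φ₁, φ₂ ∈ E′ and φ₃, φ₄ ∈ E. Thus dφ₁ ⊙ dφ₂ − dφ₃ ⊙ dφ₄ is a multiple of h at each point. Since S has dimension at least 3, some non-zero vector is annihilated by both dφ₁ and dφ₃. The multiple is therefore zero. Taking the trace gives ⟨dφ₁, dφ₂⟩ = ⟨dφ₃, dφ₄⟩, and then (3.1) gives λ′φ₁φ₂ = λφ₃φ₄. The functional was arbitrary, so (3.4) holds.

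Now φ′ vanishes exactly where Φ′² lies in (−∞, 0]. By (3.4), this is exactly where Φ² lies on a certain closed ray from the origin. That is exactly where Φ lies on a certain real line, which is the zero set of a non-zero φ″ ∈ E. So φ′ and φ″ have the same nodal domains. The first Dirichlet eigenvalue of any one of these domains is then both λ′ and λ. This contradiction proves (3.3).

*Step 3*: This step removes the other multiplicities. Choose J′ ≥ J so that the metric from Step 1 has a gap at J′. Consider the metrics in 𝒪 that have a gap at J′ and for which λ_k = λ_{k+1} has multiplicity exactly two. Among them, let h have the most gaps at indices up to J′. Choose ξ₁ and ξ₂ so that y₁q_{ξ₁} + y₂q_{ξ₂} is (1.4) on its λ_k eigenspace.

Suppose that another eigenvalue with index at most J′ is multiple, and take ξ from (3.3). The implicit function theorem gives y(s) = O(s²) such that λ_k = λ_{k+1} for h + sξ + y₁(s)ξ₁ + y₂(s)ξ₂. The other eigenvalue splits for small s ≠ 0, and the existing gaps persist. This contradicts the choice of h. So h has a gap at every j ≤ J other than k.

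*Step 4*: Use the metrics h + y₁ξ₁ + y₂ξ₂ with y in a small disk D. The gaps at j ≠ k persist. The traceless part of the operator M for λ_k is (1.4) up to O(|y|²). On ∂D it is thus homotopic to (1.4) through non-zero traceless matrices. This gives the second and third bullets. ∎

## 4. Harmonic functions on the cylinder

Fix a profile P. A function is harmonic for g_P when

$$\partial_t(\rho^{n-2}\partial_tu)+\rho^{n-2}\Delta_{\hat h(t)}u=0. \tag{4.1}$$

The word *solution* will mean a solution of (4.1) with u(t) ∈ 𝕃 for all t.

The *exponents* of a pair (a, h) are the roots α_j^− < 0 < α_j^+ of α² + (n−2)aα = λ_j(h). On an interval where P is constant, any solution has the form

$$u=\sum_j\big(c_je^{\alpha_j^+t}+d_je^{\alpha_j^-t}\big)\varphi_j, \tag{4.2}$$

with {φ_j} an orthonormal basis of eigenfunctions.

The *energy* of an 𝕃-valued function is ∫ρ^{n−2}(‖∂_t u‖² + ‖du‖²) dt, with du the differential along S measured by ĥ(t). It bounds ∫ρ^{n−2}‖u‖² dt because λ₁ has a positive lower bound. So the inhomogeneous version of (4.1) with a compactly supported, 𝕃-valued source has a unique finite energy solution.

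Since α_j^− < −½(n−2)a < α_j^+, a solution has finite energy on an end of the cylinder if and only if it is bounded there. In that case it tends to zero. Also, (4.1) implies that ∂_t(ρ^{n−2}∂_t‖u‖²) ≥ 0. The maximum principle then gives:

- *If u is bounded as t → −∞, then ‖u(t)‖ is non-decreasing.*
- *If u is bounded as t → +∞, then ‖u(t)‖ is non-increasing.*

(4.3)

### a) Growing solutions

Let φ_j and α_j^± refer to the final value of P. There is a unique solution U_j on ℝ × S that is bounded as t → −∞ and differs from e^{α_j^+ t}φ_j by a bounded function as t → +∞. It is obtained by cutting off e^{α_j^+ t}φ_j and adding a finite energy correction. Uniqueness follows from (4.3).

When the final metric has a gap at j, define

$$\mathcal H_j(P)=\mathrm{span}\{U_1,\dots,U_j\},\qquad V_j(P)=\{u(0):u\in\mathcal H_j(P)\}\subset\mathbb L. \tag{4.4}$$

Fix any β ∈ (α_j^+, α_{j+1}^+). By (4.2) and (4.3), ℋ_j(P) is the space of all solutions that are bounded as t → −∞ and are O(e^{βt}) as t → +∞. If such a solution has u(0) = 0, then it vanishes for t ≤ 0 by (4.3), and so it vanishes everywhere by [Ar]. Thus V_j(P) has dimension j.

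### b) Decaying solutions

Given f ∈ 𝕃, let w_{P,f} be the finite energy function whose energy pairing with each finite energy v equals ⟨f, v(0)⟩. It is a solution where t ≠ 0. Its energy is at most C‖f‖², and ‖w_{P,f}(t)‖ ≤ C‖f‖ for t ≥ 0. Here C depends only on P where t ≤ 0. If f ≠ 0, then w_{P,f}(0) ≠ 0, because ⟨f, w_{P,f}(0)⟩ is the energy.

Take v to be U_i, cut off where t is large. With w = w_{P,f}, this gives

$$\langle f,U_i(0)\rangle=\rho^{n-2}\big(\langle\partial_tU_i,w\rangle-\langle U_i,\partial_tw\rangle\big)\quad\text{for }t>t_P .$$

The right hand side is a non-zero multiple of the coefficient d_i in the expansion (4.2) of w. Therefore

$$f\perp V_j(P)\quad\Longrightarrow\quad \|w_{P,f}(t)\|=O(e^{\alpha_{j+1}^-t})\ \text{ as }t\to\infty. \tag{4.5}$$

### c) Slow legs that keep a gap

The next proposition says that a slow, distant leg has little effect on V_j if it keeps the gap at j. It uses E_j(t) to denote the span of the first j eigenfunctions of ĥ(t).

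**Proposition 4.1**: *Let γ_σ be a family of legs that starts at the final value of P and has a gap at j everywhere. Let A and ϑ > 0 be such that α_{j+1}^+ ≤ A and α_j^− ≤ −ϑ along the family. There exist ε₀ > 0 and t₁ ≥ t_P such that the following hold for fixed ε ≤ ε₀, with P′ = P[σ, ε, T]:*

- *As T → ∞, the space ℋ_j(P′) converges to ℋ_j(P) smoothly on compact sets, and V_j(P′) converges to V_j(P). The convergence is uniform in σ. Each u ∈ ℋ_j(P′) obeys ‖u(t)‖ ≤ e^{At}‖u(t₁)‖ for t ≥ 0.*
- *If t ≥ t₁, then the orthogonal projection of u(t) defines an isomorphism from ℋ_j(P′) to E_j(t).*
- *Let T → ∞, with σ depending on T in any way. If f_T ⊥ V_j(P′) and f_T → f in 𝕃, then*

$$\sup_{t\ge0}\ e^{\vartheta t/2}\,\|w_{P',f_T}(t)-w_{P,f}(t)\|\to0 .$$

The proof uses a three circles lemma. For t ≥ t_P, let β(t) be either ½(α_j^+ + α_{j+1}^+) or ½(α_j^− + α_{j+1}^−), evaluated at P′(t). Given a solution u for P′, set

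$$y(t)=\|u(t)\|\exp\Big(-\int_{t_P}^t\beta\Big).$$

**Lemma 4.2**: *There exist L and ε₀ > 0 such that the following holds for all ε ≤ ε₀, all σ and all T ≥ t_P. If u is a solution on [t−L, t+L] ⊂ [t_P, ∞), then y(t) ≤ ½ sup_{[t−L,t+L]} y.*

***Proof of Lemma 4.2***: If not, there are counterexamples with L → ∞ and ε → 0. Translate each so that t = 0, and scale it so that ‖u(0)‖ = 1. Along a subsequence, the coefficients of the equation converge on compact sets to those given by a single point (a, h) of the family. The function β converges to the corresponding constant.

Elliptic estimates then give a limit solution on ℝ × S with ‖u(0)‖ = 1 and ‖u(t)‖ ≤ 2e^{βt} for all t ∈ ℝ. Because of the gap, β is not an exponent of (a, h). So every coefficient in (4.2) vanishes, which contradicts ‖u(0)‖ = 1. ∎

The lemma has this consequence:

$$\text{If }y(t)\to0\text{ as }t\to\infty,\text{ then }\sup_{[t,\infty)}y=\sup_{[t,t+L]}y\ \text{ for all }t\ge t_P. \tag{4.6}$$

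***Proof of Proposition 4.1***: The three parts prove the bullets in order.

*Part 1*: Take the positive version of β. If u ∈ ℋ_j(P′), then y tends to zero. So (4.3) and (4.6) give

$$\|u(t')\|\le\|u(t+L)\|\exp\int_t^{t'}\beta\qquad\text{when }t'\ge t\ge t_P. \tag{4.7}$$

This gives the asserted bound for any t₁ ≥ t_P + L.

Now take a sequence with T → ∞, with σ arbitrary, and with u ∈ ℋ_j(P′) scaled so that ‖u(t_P + L)‖ = 1. A subsequence converges smoothly on compact sets to a non-zero solution for P. By (4.3) and (4.7), the limit lies in ℋ_j(P). In particular, its value at t = 0 is not zero. All of the spaces involved have dimension j, so the asserted convergence follows.

*Part 2*: Suppose that the second bullet fails for every choice of ε₀ and t₁. There is then a sequence with ε → 0 and t → ∞, and with u ∈ ℋ_j(P′) obeying u(t) ⊥ E_j(t) and ‖u(t+L)‖ = 1.

Translate so that t = 0 and pass to a limit, as in Lemma 4.2. The limit is a non-zero solution with constant coefficients. It is bounded as t → −∞ by (4.3), and it is O(e^{βt}) as t → +∞ by (4.7). It therefore equals ∑_{i≤j} c_i e^{α_i^+ t}φ_i. But its value at 0 is orthogonal to φ₁, …, φ_j, so it is zero. This is a contradiction.

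*Part 3*: Take the negative version of β. By (4.5), the assertion (4.6) applies to w_{P′,f_T}. It gives

$$\|w_{P',f_T}(t)\|\le Ce^{-\vartheta t}\quad\text{for }t\ge0, \tag{4.8}$$

with C independent of T and σ.

These functions have bounded energy. Any local weak limit has finite energy for P and solves the equation that defines w_{P,f}, so it is w_{P,f}. The convergence is uniform in 𝕃 on compact intervals, since H¹([0,R] × S) embeds compactly in C([0,R]; L²(S)). Together with (4.8), this proves the third bullet. ∎

## 5. Changing the order of growth

This section uses the Möbius bundle from Proposition 3.2 to change one of the spaces V_j while keeping the others nearly fixed. Throughout, P is a non-negative profile whose final value (a, h) lies in an allowed region I × 𝒪. The metric h is J-simple, and k(𝒪) ≤ k < J.

**Proposition 5.1**: *Let W be a k-dimensional space with V_{k−1}(P) ⊂ W ⊂ V_{k+1}(P), and let a′ ∈ I be less than a. There are a family of legs from (a, h) to (a′, h), a number ε > 0, and a parameter σ(T) for each large T, such that P′ = P[σ(T), ε, T] has these properties:*

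- *It is non-negative.*
- *For each j ≤ J with j ≠ k, the family has a gap at j and the conclusions of Proposition 4.1 hold.*
- *V_k(P′) converges to W as T → ∞.*

Repeated use of this proposition gives the next one.

**Proposition 5.2**: *Let f ∈ V_J(P) − V_{J−1}(P). By appending finitely many legs in I × 𝒪, one can obtain a non-negative profile P′ with final metric h such that V_{k−1}(P′) and V_k(P′) are as close as desired to V_{k−1}(P) and V_{k−1}(P) + ℝf, respectively.*

### a) Proof of Proposition 5.1

The proof has three steps.

*Step 1*: Let D be the disk from Proposition 3.2. By Proposition 3.1, a path of J-simple metrics in 𝒪 joins h to the metric at a point y₀ ∈ ∂D. Choose a smooth family of loops in D based at y₀, with the σ = 0 loop constant and the σ = 1 loop going once around ∂D.

The metric part of γ_σ follows the path, goes around the σ loop, and returns along the path. Its first component is a − (a−a′)χ. The whole family has a gap at each j ≤ J with j ≠ k. The legs γ₀ and γ₁ also have a gap at k. Fix ε and t₁ so that Lemma 2.1 and all of the corresponding versions of Proposition 4.1 apply. This gives the first two bullets for any choice of σ(T).

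*Step 2*: This step keeps track of orientations. Fix eigenfunctions φ₁, …, φ_J of ĥ, and use them to define U₁, …, U_J for P and for each P′ = P[σ, ε, T]. These bases orient the spaces ℋ_j and V_j. For fixed T they depend continuously on σ, because σ changes the equation smoothly and only on a compact set. Increase t₁ if necessary so that the projection from ℋ_j(P) to E_j(t₁) gives the orientation (φ₁, …, φ_j) for each j ≤ J.

Suppose that γ_σ has a gap at j, and that T > t₁. Let o_j(σ) ∈ {1, −1} be the holonomy of the orientation of E_j around this loop of metrics. The isomorphisms from ℋ_j(P′) to E_j(t) in Proposition 4.1 depend continuously on t ≥ t₁. For very large t, they give the orientation (φ₁, …, φ_j). At t = t₁ they therefore give o_j(σ) times this orientation. Since ℋ_j(P′) converges to ℋ_j(P) on compact sets, it follows that

$$V_j(P')\to o_j(\sigma)\,V_j(P)\quad\text{as oriented spaces, as }T\to\infty. \tag{5.1}$$

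The bundle E_{k−1} extends over D, so o_{k−1}(σ) = 1 for all σ. Also o_k(0) = 1. The third bullet of Proposition 3.2 gives o_k(1) = −1.

*Step 3*: Let e(σ, T) be the unit vector obtained by projecting the P′ version of U_k(0) orthogonally to V_{k−1}(P′)^⊥ and normalizing. Let e be its analog for P. The vector e(σ, T) is continuous in σ, and (5.1) gives

$$e(0,T)\to e\quad\text{and}\quad e(1,T)\to-e. \tag{5.2}$$

Let Π be the orthogonal complement of V_{k−1}(P) in V_{k+1}(P). This is a plane that contains e. By Proposition 4.1 for j = k−1 and j = k+1, the distance from e(σ, T) to Π tends to zero uniformly in σ.

If W = V_k(P), take σ(T) = 0. Otherwise, let ν ∈ Π be a unit vector orthogonal to W. Then ⟨e, ν⟩ ≠ 0. By (5.2) and the intermediate value theorem, each large T has a σ(T) with ⟨e(σ(T), T), ν⟩ = 0. The line spanned by e(σ(T), T) converges to W ∩ Π. Hence V_k(P′) converges to W. ∎

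### b) Proof of Proposition 5.2

Apply Proposition 5.1 at the indices j = J−1, J−2, …, k in turn. At index j, let f′ be the orthogonal projection of f to the current V_{j+1}, and take W = V_{j−1} + ℝf′.

Suppose that the earlier values of T were large enough. Then f′ is close to f, because of the preceding step (or because f ∈ V_J(P) at the first step). Also V_{j−1} is still close to V_{j−1}(P), which does not contain f. So W has dimension j and is close to V_{j−1}(P) + ℝf. The step j = k gives the proposition. ∎

## 6. Proof of Theorem 1.1

The function a is negative in this section, so the end t → +∞ is the tip of the cone. The proof has four parts.

*Part 1*: This part chooses the parameters. Take a decreasing basis of convex, open neighborhoods of h₀ whose first member is small. By repeating each member finitely many times, obtain a decreasing basis {𝒪_k}_{k ≥ k₁} with k ≥ k(𝒪_k) for all k ≥ k₁.

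Let m_k be the largest number such that Ric(ĥ) ≥ (n−2)m_k²ĥ for all h ∈ 𝒪_k. The m_k are non-decreasing and converge to 1. With I_k = (−m_k, 0), the set I_k × 𝒪_k is an allowed region. Choose a strictly decreasing sequence a_k ∈ I_k that converges to −1. Taking 𝒪_{k₁} small lets a_{k₁} be as close to −1 as desired.

Let ϑ_k be the infimum of −α_k^− over [−1,0] × 𝒪_{k₁}. These numbers are positive and non-decreasing, and they tend to infinity.

*Part 2*: This part constructs non-negative profiles P_k and vectors f_k ∈ 𝕃 for k ≥ k₁. With w_k = w_{P_k,f_k}, they have the following properties:

- *The final value of P_k is (a_k, h_k), where h_k ∈ 𝒪_k is k-simple.*
- *P_{k+1} = P_k for t ≤ k.*
- *f_k ⊥ V_k(P_k).*
- *sup_{t≥0} e^{ϑ_k t/2}‖w_{k+1}(t) − w_k(t)‖ ≤ 2^{−k}.*

(6.1)

Take P_{k₁} to be constant, with h_{k₁} any k₁-simple metric in 𝒪_{k₁}. Take f_{k₁} ⊥ V_{k₁}(P_{k₁}), scaled so that ‖w_{k₁}(0)‖ = 1. The passage from k to k+1 uses two legs.

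For the first leg, use Proposition 3.1 to choose a (k+2)-simple metric h_{k+1} ∈ 𝒪_{k+1} and a path of k-simple metrics in 𝒪_k from h_k to h_{k+1}. Lower a along this path by so little that it stays in I_k and above a_{k+1}. Append this leg with ε small, and call the result P. Let f be the projection of f_k to V_k(P)^⊥. Proposition 4.1 implies first that f → f_k as T → ∞. It then implies that w_{P,f} → w_k in the norm from the last bullet of (6.1). Fix T ≥ k so that the difference is at most 2^{−k−1}.

The second leg gains one more orthogonality condition. The space V_{k+2}(P) ∩ f^⊥ contains V_k(P) and has dimension at least k+1. Choose a (k+1)-dimensional subspace W of it that contains V_k(P). Apply Proposition 5.1 in I_{k+1} × 𝒪_{k+1} at the index k+1, with J = k+2 and a′ = a_{k+1}. Call the result P_{k+1}.

Let f_{k+1} be the projection of f to V_{k+1}(P_{k+1})^⊥. Since f ⊥ W, this converges to f as T → ∞. It is orthogonal to V_k(P_{k+1}), and the family of legs keeps the gap at k. So the third bullet of Proposition 4.1 applies with j = k. For large T, the second change is also at most 2^{−k−1}. This gives (6.1).

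*Part 3*: The profiles P_k stabilize on each half line (−∞, R]. Their limit (a(t), h(t)) converges to (−1, h₀) as t → ∞. Let g be its metric (2.1), which has non-negative Ricci curvature.

Set r(t) = ∫_t^∞ ρ and view r as the radial coordinate on ℝⁿ−0. Then

$$g=dr^2+\rho^2\hat h,\qquad \rho(t)=\int_t^\infty|a|\,\rho. \tag{6.2}$$

Thus |a_{k₁}| ≤ ρ/r ≤ 1, and ρ/r → 1 as r → 0. It follows that g extends continuously to the origin, where it equals g_E. It obeys the bounds in the theorem if 𝒪_{k₁} is small and a_{k₁} is close to −1. This proves the first bullet.

To obtain the smooth metrics, append to P_k a slow leg in I_k × 𝒪_k that ends with the metric h₀. Then keep h = h₀ and lower a smoothly to −1. The Ricci curvature stays non-negative by (2.2). The final value (−1, h₀) describes a punctured Euclidean ball. The result is therefore a smooth, complete metric on ℝⁿ, and it obeys the same bounds in its own radial coordinate.

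This metric agrees with g where t ≤ t_{P_k}. In both metrics, the rest of the space has diameter tending to zero as k → ∞. This proves the second bullet.

*Part 4*: By (6.1), the functions w_k converge uniformly in 𝕃 on [0, ∞). The limit u is harmonic for g where t > 0. Since k₁ ≥ 2, it obeys ‖u(0)‖ ≥ ½, so by continuity it is not identically zero where t > 0. By [Ar], it does not vanish on any open subset of this region. The region contains the punctured unit ball because r(0) ≥ ρ(0) = 1.

Fix k. The function e^{ϑ_k t/2}‖w_k(t)‖ is bounded on [0, ∞) by (4.5). Since the ϑ_k are non-decreasing, summing the last bullet of (6.1) gives

$$\|u(t)\|\le C_k\,e^{-\vartheta_kt/2}\quad\text{for }t\ge0. \tag{6.3}$$

Equation (4.1) is uniformly elliptic on cylinders of unit length, so the same bound holds for sup_S |u(t)| when t ≥ 1. Now e^{−t} ≤ ρ ≤ r for t ≥ 0, and ϑ_k → ∞. Hence u = O(r^N) for every N.

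Set u = 0 at the origin. The Caccioppoli inequality on dyadic annuli shows that u has finite energy near the origin. A point has zero capacity, so u is weakly harmonic across it. This proves the third bullet. ∎

## 7. Proof of Theorem 1.2

The function a is positive in this section, so the end t → +∞ is the large end of the cone. Fix an allowed region I × 𝒪 with 𝒪 small and with a_− = inf I close to 1. Set k = k(𝒪). Choose B so that α_{k+1}^+ ≤ B − 1 on I × 𝒪, and write

$$\|u\|_B=\sup_{t\ge0}e^{-Bt}\|u(t)\|.$$

Call (P, u) a *good pair* if P is non-negative, its final value lies in I × 𝒪, its final metric is k-simple, and u ∈ ℋ_k(P) − ℋ_{k−1}(P). The following lemma inserts one interval of large frequency.

**Lemma 7.1**: *Let (P, u) be a good pair, and fix N, R and ζ > 0. There is a good pair (P′, u′) such that P′ = P for t ≤ R, such that ‖u′ − u‖_B < ζ, and such that ‖u′(T)‖ > e^N‖u′(T−1)‖ for some T > R + 1.*

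The lemma is proved after the theorem.

***Proof of Theorem 1.2***: Start with (a, h) = (1, h₀) for t ≤ 0, which describes a punctured Euclidean ball. Lower a into I while keeping h = h₀. Then append a slow leg that ends at a k-simple metric. This profile and its solution U_k form a good pair.

Apply Lemma 7.1 repeatedly, with N and R tending to infinity. Choose the numbers ζ to be summable, and so small that each strict inequality already obtained holds in the limit.

The limit profile defines a metric g on ℝⁿ with radial coordinate r = ∫_{−∞}^t ρ. As in (6.2), one has g = dr² + ρ²ĥ and a_− ≤ ρ/r ≤ 1. So g is smooth and complete, has non-negative Ricci curvature, and obeys the required bounds.

The solutions converge for t ≥ 0, and therefore for all t by (4.3). The limit u is bounded near the origin, so it extends to a harmonic function on ℝⁿ. It has polynomial growth, by elliptic estimates, because ‖u‖_B is finite and r ≥ e^{a_− t} for t ≥ 0. By construction, ∂_t log‖u(t)‖ is unbounded as t → ∞.

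It remains to compare this with (1.3). The Green's function with pole at the origin is a multiple of ∫_t^∞ ρ^{2−n}. So b depends only on t, and a_− ≤ ∂_t log b ≤ 1. The integral of b^{1−n}u²|∇b| over {t} × S is a constant multiple of ‖u(t)‖². Green's identity then gives

$$N_u(b(t))=\frac{\partial_t\log\|u(t)\|}{\partial_t\log b(t)}\ \ge\ \partial_t\log\|u(t)\| .$$

Thus N_u is unbounded. ∎

***Proof of Lemma 7.1***: The proof has four steps.

*Step 1*: Fix J > k so that α_J^+ > N on I × 𝒪. Use Proposition 3.1 to append a slow leg of k-simple metrics that ends at a J-simple metric. Apply the first bullet of Proposition 4.1 with j = k−1 and j = k. If the leg is appended far enough out, this gives a good pair whose solution is as close to u as desired in ‖·‖_B. One can therefore assume that the final value (a, h) of P has h being J-simple. Let φ_j and α_j = α_j^+ refer to this final value.

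*Step 2*: This step builds a model that does not depend on T. Apply Proposition 5.2 to the constant profile (a, h), with f = φ_J + θφ_k and θ > 0 small. The result is a non-negative profile Q that equals (a, h) for t ≤ 0. The space V_{k−1}(Q) is close to span(φ₁, …, φ_{k−1}), and V_k(Q) is close to span(φ₁, …, φ_{k−1}, f).

If these approximations are good enough, then ℋ_k(Q) has a basis v₁, …, v_k with

$$v_i=e^{\alpha_it}\varphi_i+\sum_{j>k}c_{ij}e^{\alpha_jt}\varphi_j\quad\text{for }t\le0, \tag{7.1}$$

and θv_k(0) is close to φ_J. Because α_J > N, it follows that

$$\|v_k(0)\|>e^N\|v_k(-1)\|. \tag{7.2}$$

Also, v_k ∉ ℋ_{k−1}(Q), because v_k(0) is orthogonal to φ₁, …, φ_{k−1}.

*Step 3*: This step attaches the model to P. For large T, let P′ equal P for t ≤ T and equal Q(t−T) for t ≥ T. This profile is non-negative. Write u = ∑_{i≤k} c_iU_i, so that c_k ≠ 0. Define

$$p=\sum_{i\le k}c_ie^{\alpha_it}\varphi_i,\qquad v(t)=\sum_{i\le k}c_ie^{\alpha_iT}v_i(t-T).$$

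On [t_P, T], the functions u, p and v solve the same equation, and

$$\|u-p\|\le Ce^{\alpha_1^-t},\qquad \|v-p\|\le Ce^{(\alpha_k-\alpha_{k+1})T}e^{\alpha_{k+1}t}, \tag{7.3}$$

with C independent of T.

Let ũ equal u for t ≤ t_P and equal v for t ≥ T. In between, set

$$\tilde u=p+\chi(T-t)(u-p)+\chi(t-t_P)(v-p).$$

This function solves the equation for P′ except on [t_P, t_P+1] and on [T−1, T]. Divide (4.1) by ρ^{n−2}, and measure the error in L² with weight ρ^{n−2}. By (7.3), the errors on these two intervals are at most

$$Ce^{(\alpha_k-\alpha_{k+1})T}\quad\text{and}\quad Ce^{(\alpha_1^-+\frac12(n-2)a)T}.$$

Both tend to zero. There is thus a correction z, with energy tending to zero, such that u′ = ũ + z lies in ℋ_k(P′). Since ρ ≥ 1 for t ≥ 0, the supremum of ‖z(t)‖ over t ≥ 0 also tends to zero.

*Step 4*: This step checks the conclusions. On [0, T], the function e^{−Bt}‖u′ − u‖ tends to zero uniformly, by (7.3). On [T, ∞), both ‖u‖ and ‖v‖ are at most Ce^{(B−1)t} with C independent of T. Hence ‖u′ − u‖_B → 0 as T → ∞.

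Because α_i < α_k for i < k, the function e^{−α_kT}v(T + ·) converges in ℋ_k(Q) to c_kv_k. This limit is not in ℋ_{k−1}(Q), and u′ − v is bounded for t ≥ T. So u′ ∉ ℋ_{k−1}(P′) when T is large, and (P′, u′) is a good pair.

Finally, e^{−α_kT}u′(T + ·) converges to c_kv_k on [−1, 0]. So (7.2) gives ‖u′(T)‖ > e^N‖u′(T−1)‖ when T is large. ∎
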